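\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\st}{\mathfrak{s}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sch}{Sch}

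\title[Marked rigidity for manifolds of Epstein type]{Marked boundary and marked length spectrum rigidity for manifolds of Epstein type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a metric on a compact manifold of dimension $n\geq3$ of \emph{Epstein type} if it is locally conformally flat, its Schouten tensor is negative definite, and the boundary, if there is one, is strictly convex. These metrics are negatively curved but obey no pinching condition. We show that each of them, and each metric $C^2$-close to one of them, is determined by its marked boundary distance among all metrics of Anosov type or, on a closed manifold, by its marked length spectrum among all Anosov metrics. Both results come from a comparison principle: an arbitrary Riemannian manifold with longer marked lengths has larger volume, and equality forces a Riemannian covering. The comparison map is built from Steiner points. Its Jacobian is controlled by a monotonicity property of the Steiner point under M\"obius transformations.
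\end{abstract}

\maketitle

\section{Introduction}

\subsection{Marked rigidity in higher dimensions}

Let $M$ be a smooth compact connected oriented manifold of dimension $n$, and let $g$ be a smooth metric on $M$. If $M$ has a boundary, the \emph{marked boundary distance} $d_g(x,y,c)$ is the least length of a curve in the homotopy class $c$ of curves from $x\in\partial M$ to $y\in\partial M$. If $M$ is closed, the \emph{marked length spectrum} $L_g(c)$ is the least length of a loop in the free homotopy class $c$.

It is conjectured that $d_g$ determines $g$ among metrics of \emph{Anosov type}, that is, metrics with strictly convex boundary, without conjugate points, and whose trapped set is hyperbolic; see \cite[Conjecture 1.6]{CGL22}. Erchenko and Lefeuvre \cite{EL23} proved this for $n=2$. The closed counterpart is the conjecture of Burns and Katok \cite{BK85} that $L_g$ determines $g$ among negatively curved metrics, and it is expected to hold among Anosov metrics as well. We prove both conjectures in every dimension $n\geq3$ when one of the two metrics lies in, or near, the following class. Recall that the Schouten tensor is
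\[
\Sch_g:=\frac1{n-2}\Big(\mathrm{Ric}_g-\frac{\mathrm{scal}_g}{2(n-1)}\,g\Big).
\]

\begin{definition}
Let $n\geq3$. A metric on $M$ is of \emph{Epstein type} if it is locally conformally flat, its Schouten tensor is negative definite, and $\partial M$ is empty or strictly convex.
\end{definition}

The name refers to Epstein's correspondence between conformally flat metrics and hypersurfaces of hyperbolic space \cite{Eps84,EGM09}. Under it, negativity of the Schouten tensor means that the principal curvatures lie in $(-1,1)$.

\begin{theorem}\label{theorem:boundary}
Assume that $\partial M\neq\emptyset$. There is a $C^2$-open set $\mc U$ of smooth metrics on $M$, containing every metric of Epstein type, with the following property. If $g\in\mc U$ and $g'$ is any metric of Anosov type with $d_{g'}=d_g$, then $g'=\phi^*g$ for a smooth diffeomorphism $\phi$ which fixes $\partial M$ and is homotopic to the identity relative to $\partial M$.
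\end{theorem}

\begin{theorem}\label{theorem:closed}
Assume that $M$ is closed. There is a $C^2$-open set $\mc U$ of smooth metrics on $M$, containing every metric of Epstein type, with the following property. If $g\in\mc U$ and $g'$ is any Anosov metric with $L_{g'}=L_g$, then $g'=\phi^*g$ for a smooth diffeomorphism $\phi$ homotopic to the identity.
\end{theorem}

These are global statements. The metric $g'$ is not assumed to be close to $g$, conformally flat, or negatively curved.

For a locally conformally flat metric, the sectional curvature of a plane is the trace of $\Sch_g$ on that plane. Metrics of Epstein type are therefore negatively curved. They are easy to produce, because
\begin{equation}\label{equation:schouten}
g=u^{-2}|dz|^2\quad\Longrightarrow\quad \Sch_g=u^{-1}\Hess u-\tfrac12u^{-2}|\nabla u|^2\,|dz|^2 ,
\end{equation}
so that any strictly concave $u>0$ will do. For instance, take a hyperbolic manifold, closed or with strictly convex boundary, and finitely many disjoint embedded balls in it. In each ball the metric is given by $u_0=(1-|z|^2)/2$. Replace $u_0$ by $\chi(u_0)$, where $\chi'>0$, $\chi''\leq0$, and $\chi(u_0)=u_0$ near the boundary of the ball. The result is of Epstein type, and it is almost flat where $\chi$ is almost constant. One obtains in this way metrics whose curvature is $-1$ on an open set and is arbitrarily close to $0$ outside an arbitrarily small fraction of the volume. In particular, no pinching condition is hidden in the definition.

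Let us review earlier work. On surfaces, boundary rigidity is due to Pestov and Uhlmann \cite{PU05} for simple disks, and marked boundary rigidity to Guillarmou and Mazzucchelli \cite{GM18} in negative curvature and to \cite{EL23} in general. For closed surfaces, see Croke \cite{Cro90}, Otal \cite{Ota90} and Guillarmou--Lefeuvre--Paternain \cite{GLP25}. For closed manifolds of dimension $n\geq3$, Katok \cite{Kat88} treated two metrics in the same conformal class, and Guillarmou and Lefeuvre \cite{GL19} two nearby metrics. Hamenst\"adt \cite{Ham99}, using the theorem of Besson--Courtois--Gallot \cite{BCG95}, proved that locally symmetric metrics are globally rigid. We know of no other globally rigid negatively curved metrics in the literature; see \cite{CS26,Hum26} for recent accounts. With boundary, Stefanov--Uhlmann--Vasy \cite{SUV21} obtained global rigidity under a convex foliation condition, which cannot hold across a convex core with nonempty interior. For a general hyperbolic trapped set, there are local results \cite{Lef20,CGL22} and a result for two analytic metrics \cite{GGJ22}.

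We do not settle either conjecture in full. Negativity of the Schouten tensor is stronger than negativity of the curvature, and the size of $\mc U$ around a given metric of Epstein type is not explicit.

\subsection{A comparison principle: from lengths to volumes}

The two theorems follow from a statement in which the second manifold is arbitrary. Let $(N,g')$ be a compact connected oriented Riemannian $n$-manifold. We say that a smooth map $f\colon N\to M$ \emph{dominates} $g$ in the following two cases.
\begin{enumerate}[label=(\alph*)]
\item $M$ and $N$ are closed, $\deg f\neq0$, and every loop $c$ in $N$ has length at least $L_g([f\circ c])$.
\item $\partial M\neq\emptyset$, the map $f$ restricts to a diffeomorphism $\partial N\to\partial M$, and every curve $c$ in $N$ from $x\in\partial N$ to $y\in\partial N$ has length at least $d_g(f(x),f(y),[f\circ c])$.
\end{enumerate}
In case (b), $\deg f=\pm1$.

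\begin{theorem}[Comparison principle]\label{theorem:volume}
Every metric $g_0$ of Epstein type on $M$ has a $C^2$-neighborhood $\mc U_{g_0}$ such that, if $g\in\mc U_{g_0}$ and $f\colon(N,g')\to M$ dominates $g$, then
\[
\vol_{g'}(N)\geq|\deg f|\,\vol_g(M).
\]
Equality holds if and only if $f$ is homotopic, relative to the boundary, to a Riemannian covering $(N,g')\to(M,g)$.
\end{theorem}

For $N=M$ closed, this says that $L_{g'}\geq L_g$ implies $\vol_{g'}(M)\geq\vol_g(M)$. In negative curvature this implication is a conjecture of Croke. It is known on surfaces \cite{CD04,CS26}, for locally symmetric $g$ \cite{BCG95}, and for $g'$ close to $g$ \cite{GL19}. For $M$ a ball, Theorem \ref{theorem:volume} concerns the filling problem of Gromov \cite{Gro83}:

\begin{corollary}
A ball of Epstein type is the unique minimal filling of its boundary distance function among compact oriented Riemannian manifolds.
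\end{corollary}

Burago and Ivanov conjectured this for all simple metrics, and proved it for metrics close to a flat or a hyperbolic one \cite{BI10,BI13}.

As in \cite{BCG95,BI10,BI13}, we deform $f$ into a map with Jacobian at most $1$. The starting point is the flat case of \cite{BI10}. There one extends each linear function $\la\cdot,\theta\ra$ to a $1$-Lipschitz function $h(\cdot,\theta)$ on $N$, and sends $x$ to $n\int h(x,\theta)\theta\dd\theta$. This is the formula for the Steiner point of a convex body with support function $h(x,\cdot)$. We perform this construction in a chart centered at a variable point $y$, and send $x$ to the point $y$ which is its own Steiner point. The Jacobian then acquires a denominator, which records how the Steiner point moves when the chart changes.

For a metric of Epstein type the charts differ by M\"obius transformations, and the denominator is $\det(\one+QA)$ with $A=-\Sch_g$. The main observation is that $Q$ is symmetric and nonnegative, by the Poincar\'e inequality for even functions on the sphere (Lemma \ref{lemma:sphere}). The denominator is thus at least $1$, however large or anisotropic the curvature is. For this to work, functions have to be extended by an odd rule which only sees their level sets. We call such a rule a median. For a general negatively curved metric the denominator is not of this form, and this is where our method stops.

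\section{Preliminaries}

We fix a metric $g_0$ of Epstein type on $M$. We denote by $Y$ the universal cover of $M$ and by $\Gamma$ its deck group. The letters $C,c$ denote positive constants which depend only on $(M,g_0)$.

\subsection{The light cone}

Let $\mc L$ be the cone of nonzero future null vectors in Minkowski space $(\R^{n+1,1},\la\cdot,\cdot\ra)$. Its projectivization is the conformal sphere $\Sph^n$. For $\psi,\eta\in\mc L$ we have $\la\psi,\eta\ra\leq0$, with equality only if $[\psi]=[\eta]$ in $\Sph^n$. If $\la\psi,\eta\ra=-1$, the space $V=\{\psi,\eta\}^\perp$ is Euclidean, and
\[
V\ni W\longmapsto\psi+W+\tfrac12|W|^2\eta\in\mc L
\]
is an isometric embedding. It is the stereographic parametrization of $\Sph^n$ with origin $[\psi]$ and point at infinity $[\eta]$.

By Liouville's theorem, $g_0$ defines a M\"obius structure on $M$. If $\partial M\neq\emptyset$, we extend this structure and the conformal factor to a thin exterior collar. This gives a slightly larger manifold of Epstein type, whose universal cover $Y^+$ contains $Y$ in its interior. If $M$ is closed, we set $Y^+=Y$. In $Y^+$ and in $Y$, any two points are joined by a unique geodesic.

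Let $A$ be the symmetric endomorphism defined by $-\Sch_{g_0}$, so that $A\geq c$. By a classical theorem of Brinkmann (see \cite{Bri23,AD89}), there are smooth maps $\psi,\eta\colon Y^+\to\mc L$, unique up to a Lorentz transformation, such that
\[
\la d\psi,d\psi\ra=g_0,\qquad\la\psi,\eta\ra=-1,\qquad\la d\psi,\eta\ra=0 .
\]
They satisfy
\begin{equation}\label{equation:structure}
\nabla d\psi=g_0\,\eta+g_0(A\cdot,\cdot)\,\psi,\qquad d\eta=d\psi\circ A .
\end{equation}
Concretely, if $g_0=u^{-2}|dz|^2$ in a stereographic chart, then $\psi$ is the parametrization above divided by $u$. One checks \eqref{equation:structure} from \eqref{equation:schouten} in a chart where $u=1$ and $du=0$ at the given point.

We identify $T_yY^+$ with $\{\psi(y),\eta(y)\}^\perp$ through $d\psi$, and introduce the nonnegative functions
\[
q(y,z):=-\la\psi(y),\psi(z)\ra,\quad r(y,z):=-\la\eta(y),\eta(z)\ra,\quad s(y,z):=-\la\eta(y),\psi(z)\ra .
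\]
By \eqref{equation:structure}, their Hessians in $z$ satisfy
\[
\Hess_zs=r\,g_0+s\,g_0(A\cdot,\cdot),\qquad\Hess_zq=s(z,y)\,g_0+q\,g_0(A\cdot,\cdot).
\]
At $z=y$ we have $s=1$, $q=0$ and $d_zs=d_zq=0$. Thus $s$ is convex in $z$ and $s\geq1$. Integrating along geodesics, we get
\begin{equation}\label{equation:s}
s(y,z)\geq1+c\,d(y,z)^2,\qquad q(y,z)\geq c\,d(y,z)^2 .
\end{equation}
In particular $[\psi]\colon Y^+\to\Sph^n$ is injective. We define the \emph{osculating chart} $\Psi^0_y\colon Y^+\to T_yY^+$ by
\begin{equation}\label{equation:chart}
\psi(z)=s(y,z)\big(\psi(y)+W+\tfrac12|W|^2\eta(y)\big),\qquad W=\Psi_y^0(z).
\end{equation}
It is injective, with $\Psi^0_y(y)=0$ and $d\Psi^0_y(y)=\one$, and
\begin{equation}\label{equation:conformal}
|d\Psi^0_y|^2=s(y,\cdot)^{-2}g_0 .
\end{equation}
The functions $q,r,s$ and the charts $\Psi^0$ are compatible with the action of $\Gamma$.

\begin{lemma}\label{lemma:osculating}
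Let $y,z\in Y$, $e\in T_yY$ and $W=\Psi^0_y(z)$. Then $|W|\leq C$ and $r(y,z)\leq Cs(z,y)$, and $|W|\geq c$ if $d(y,z)\geq1$. The covariant derivative of the vector field $y\mapsto\Psi^0_y(z)$ is
\begin{equation}\label{equation:derivative0}
\nabla_eW=-e-\tfrac12|W|^2Ae+\la Ae,W\ra W .
\end{equation}
\end{lemma}

\begin{proof}
As $A$ is invertible, both $[\psi]$ and $[\eta]$ are local diffeomorphisms on the interior of $Y^+$. Their images are disjoint because $s>0$. Let $y$ vary in a compact subset of $Y$. Then $[\eta(y)]$ stays at positive distance from $[\psi](Y)$, which bounds $|W|$. The point $[\psi(y)]$ stays at positive distance from $[\eta](Y)$, which bounds
\[
r(y,z)/s(z,y)=\la\eta(y),\eta(z)\ra/\la\psi(y),\eta(z)\ra .
\]
Since $[\psi]$ is injective, $[\psi(y)]$ also stays at positive distance from $\{[\psi(z)] : d(y,z)\geq1\}$, which gives the lower bound on $|W|$. The bounds extend to all $y$ by cocompactness.

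Let $y$ move with velocity $e$, and let $\theta\in T_yY$ be parallel. By \eqref{equation:structure}, the derivative of $s\la W,\theta\ra=\la\psi(z),\theta\ra$ is $-s\la e,\theta\ra-q\la Ae,\theta\ra$, and that of $s$ is $-s\la Ae,W\ra$. As $q=\frac12s|W|^2$, this gives \eqref{equation:derivative0}.
\end{proof}

\subsection{Charts for nearby metrics}

Let $g$ be a smooth metric on $M$ with $\|g-g_0\|_{C^2}\leq\eps$. The number $\eps>0$ will be decreased finitely many times, in a way which depends only on $g_0$. To begin with, we ask that $g$ be negatively curved with strictly convex boundary. From now on, lengths, scalar products and covariant derivatives on $Y$ refer to $g$, except in expressions involving $\Psi^0$. We replace $A$ by its $g$-symmetric part, which changes it by $O(\eps)$ and preserves the bound $A\geq c$.

\begin{lemma}\label{lemma:charts}
For $\eps$ small, there is a smooth $\Gamma$-equivariant family of injective immersions $\Psi_y\colon Y\to T_yY$, $y\in Y$, with $\Psi_y(y)=0$, such that:
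\begin{enumerate}[label=(\roman*)]
\item $|\Psi_y-\Psi_y^0|\leq C\eps|\Psi_y^0|$;
\item $\Psi_y$ is $1$-Lipschitz, and $|d\Psi_y(z)|\leq C/s(y,z)$;
\item $\nabla_e\Psi_y=-Z_e\circ\Psi_y$, and this derivative in $y$ exists uniformly on $Y$. Here $Z_e$ is linear in $e$, is continuous on the compact set $K_y:=\overline{\Psi_y(Y)}$, and satisfies
\[
\big|Z_e(W)-e-\tfrac12|W|^2Ae+\la Ae,W\ra W\big|\leq C\eps|W|^2|e| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $D:=\nabla^g-\nabla^{g_0}$ is a symmetric tensor with $\|D\|_{C^1}\leq C\eps$. Set
\[
\Psi_y:=\Theta_y\circ\Psi_y^0,\qquad\Theta_y(W):=W+\tfrac12D_y(W,W).
\]
On the ball $\{|W|\leq C\}$, the map $\Theta_y$ is a diffeomorphism onto its image, $O(\eps)$-close to the identity. This gives (i), and the second part of (ii) by \eqref{equation:conformal}.

Consider the tensors $k:=g-|d\Psi_y|^2$ and $k_0:=g_0-|d\Psi^0_y|^2$ on $Y$. By \eqref{equation:s} and \eqref{equation:conformal}, we have $k_0\geq c\min(1,d(y,\cdot)^2)\,g_0$. The $g_0$-Hessian of $\Psi_y^0$ vanishes at $y$, since $d_zs=0$ there. By the choice of $\Theta_y$, the $g$-Hessian of $\Psi_y$ vanishes at $y$ too. Hence $k$ and $k_0$ vanish at $y$ together with their first derivatives. Moreover, $k-k_0$ is $O(\eps)$ in $C^0(Y)$ and in $C^2(B(y,1))$. It follows that $|k-k_0|\leq C\eps\min(1,d(y,\cdot)^2)$. So $k\geq0$ for $\eps$ small, which proves (ii).

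Finally, let $W=\Psi_y^0(z)$ and let $\dot W=-e+O(|W|^2|e|)$ be the right-hand side of \eqref{equation:derivative0}. Then
\[
\nabla_e\Psi_y(z)=\dot W+D(W,\dot W)+\tfrac12(\nabla^{g_0}_eD)(W,W)+D(e,\Theta_y(W)).
\]
The terms $-D(W,e)$ and $D(e,W)$ cancel, so this equals $\dot W+O(\eps|W|^2|e|)$. It is a polynomial in the bounded quantity $W$, with coefficients smooth in $y$, which gives the uniformity. Substituting $W=\Theta_y^{-1}(\Psi_y(z))$ yields (iii).
\end{proof}

\section{Medians and their Steiner points}

\subsection{Extension of functions by level sets}

\begin{definition}
A \emph{median} on $Y$ is a real-valued map $T$, defined on bounded Lipschitz functions on $Y$, such that:
\begin{enumerate}[label=(M\arabic*)]
\item $T(-\ell)=-T(\ell)$, and $T(\ell+t)=T(\ell)+t$ for $t\in\R$;
\item if $T(\ell)>t$ and $\{\ell\geq t\}\subset\{\ell'>t'\}$, then $T(\ell')\geq t'$.
\end{enumerate}
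\end{definition}

Evaluation at a point is a median, but medians are in general not linear. They resemble the quasi-states of Aarnes \cite{Aar91}. The axioms give at once
\begin{equation}\label{equation:sup}
\inf\ell\leq T(\ell)\leq\sup\ell,\qquad|T(\ell)-T(\ell')|\leq\sup|\ell-\ell'| .
\end{equation}

Let $f\colon(N,g')\to M$ dominate $g$. As $\deg f\neq0$, the group $f_*\pi_1(N)$ has finite index in $\Gamma$. Replacing $M$ by a finite cover does not change $Y$ or the constants, so we assume that $f_*$ is onto. Let $X$ be the cover of $N$ associated with $\ker f_*$. Then $\Gamma$ acts cocompactly on $X$, and $f$ lifts to a proper equivariant map $\tilde f\colon X\to Y$ of degree $\deg f$. The next lemma is standard.

\begin{lemma}\label{lemma:coarse}
In case (a), there is $R\geq0$ such that $d(\tilde fx,\tilde fx')\leq d(x,x')+R$ for all $x,x'\in X$. In case (b), $d(\tilde fx,\tilde fx')\leq d(x,x')$ for all $x,x'\in\partial X$.
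\end{lemma}

\begin{proof}
Case (b) restates the hypothesis. In case (a), fix $x_0\in X$ and let $o=\tilde fx_0$. The hypothesis says that the translation length $L(\gamma)$ of $\gamma\in\Gamma$ on $Y$ is at most $d(x_0,\gamma x_0)$. By cocompactness, it suffices to bound $d(o,\gamma o)-d(x_0,\gamma x_0)$ from above.

Suppose that this quantity tends to $+\infty$ along a sequence $\gamma_k$. We may assume that $\gamma_ko\to\xi$ and $\gamma_k^{-1}o\to\xi'$ in $\partial_\infty Y$. Since $\Gamma$ fixes no point at infinity, there is $\beta\in\Gamma$ with $\beta^{-1}\xi'\neq\xi$. The points $(\gamma_k\beta)^{\pm1}o$ then have distinct limits, so the axes of $\gamma_k\beta$ stay at bounded distance from $o$. Hence
\[
d(o,\gamma_ko)\leq L(\gamma_k\beta)+O(1)\leq d(x_0,\gamma_kx_0)+O(1),
\]
a contradiction.
\end{proof}

\begin{proposition}\label{proposition:medians}
There are $R\geq0$ and a $\Gamma$-equivariant family $(T_x)_{x\in X}$ of medians on $Y$ such that, for every bounded Lipschitz function $\ell$:
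\begin{enumerate}[label=(\roman*)]
\item if $\ell$ is $1$-Lipschitz, then so is $x\mapsto T_x(\ell)$;
\item $T_x(\ell)$ lies between the minimum and the maximum of $\ell$ on $\overline B(\tilde fx,R)$;
\item $T_x(\ell)=\ell(\tilde fx)$ if $x\in\partial X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_0=X$ in case (a) and $X_0=\partial X$ in case (b). For a $1$-Lipschitz function $u$ on $Y$, consider the average of the two McShane--Whitney extensions,
\[
E_xu:=\tfrac12\inf_{x'\in X_0}\big(u(\tilde fx')+d(x,x')\big)+\tfrac12\sup_{x'\in X_0}\big(u(\tilde fx')-d(x,x')\big).
\]
By Lemma \ref{lemma:coarse} and cocompactness, $|E_xu-u(\tilde fx)|\leq R$ for some $R$ independent of $u$ and $x$, and $E_xu=u(\tilde fx)$ for $x\in\partial X$. The number $E_xu$ is $1$-Lipschitz in $x$. As a function of $u$ it is odd and nondecreasing, and it commutes with the addition of constants. We put $E_x(\pm\infty)=\pm\infty$.

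We apply $E_x$ to the signed distance to a level set,
\[
\sigma_{\ell,t}(z):=d(z,\{\ell\leq t\})-d(z,\{\ell\geq t\}).
\]
If one of the two sets is empty, this function is identically $\pm\infty$. Otherwise it is $1$-Lipschitz, because a geodesic from one set to the other meets $\{\ell=t\}$. For the same reason, if $\ell$ is $\Lambda$-Lipschitz and $t<t'$, then
\begin{equation}\label{equation:slope}
\sigma_{\ell,t}\geq\sigma_{\ell,t'}+(t'-t)/\Lambda .
\end{equation}
So there is a unique number $T_x(\ell)$ such that $E_x\sigma_{\ell,t}$ is positive for $t<T_x(\ell)$ and negative for $t>T_x(\ell)$.

Axiom (M1) follows from $\sigma_{-\ell,-t}=-\sigma_{\ell,t}$. Axiom (M2) holds because the inclusion $\{\ell\geq t\}\subset\{\ell'>t'\}$ implies $\sigma_{\ell,t}\leq\sigma_{\ell',t'}$. If $\Lambda=1$ and $t<T_x(\ell)-d(x,x')$, then $E_x\sigma_{\ell,t}>d(x,x')$ by \eqref{equation:slope}, and so $E_{x'}\sigma_{\ell,t}>0$. This proves (i). If $\ell>t$ on $\overline B(\tilde fx,R)$, then $\sigma_{\ell,t}(\tilde fx)>R$, and so $E_x\sigma_{\ell,t}>0$. Together with (M1), this proves (ii). For $x\in\partial X$ the same argument applies with $R=0$.
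\end{proof}

\subsection{An inequality on the sphere}

Let $V$ be a Euclidean space of dimension $n$, and let $\mathrm d\theta$ be the uniform probability measure on its unit sphere. We write $\theta_e=\la\theta,e\ra$, so that $n\int\theta_e\,\theta\dd\theta=e$.

\begin{lemma}\label{lemma:sphere}
Let $h$ be an odd Lipschitz function on the unit sphere, let $w:=\nabla h+h\theta$, and let $m\geq|w|^2$ be a bounded measurable function. Define $P\in V$ and $Q\in\mathrm{End}(V)$ by
\begin{equation}\label{equation:Q}
P:=n\int h\,\theta\dd\theta,\qquad Qe:=n\int\big(\tfrac12m\,\theta_e-h\la w,e\ra\big)\theta\dd\theta .
\end{equation}
Then $Q$ is symmetric, and
\[
\la Qe,e\ra\geq\frac n2\int(m-|w|^2)\theta_e^2\dd\theta-\la P,e\ra^2,\qquad\Tr Q\geq\frac{n-2}2\int m\dd\theta .
\]
\end{lemma}

\begin{proof}
On the sphere, $\mathrm{div}(\theta_{e'}\nabla\theta_e)=\la e,e'\ra-n\theta_e\theta_{e'}$. Integrating against $h^2$ gives
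\begin{equation}\label{equation:parts}
2\int h\,\theta_{e'}\la\nabla h,e\ra\dd\theta=\int h^2\big(n\theta_e\theta_{e'}-\la e,e'\ra\big)\dd\theta .
\end{equation}
Therefore
\begin{equation}\label{equation:Qsym}
\la Qe,e'\ra=\frac n2\int\Big(\big(m-(n+2)h^2\big)\theta_e\theta_{e'}+h^2\la e,e'\ra\Big)\dd\theta ,
\end{equation}
which is symmetric. The trace is $\frac n2\int(m-2h^2)$. Since $h$ has mean zero, $\int|\nabla h|^2\geq(n-1)\int h^2$, and so $\int m\geq n\int h^2$. The bound on the trace follows.

Now let $|e|=1$ and $k:=h\theta_e$. By \eqref{equation:parts},
\[
\int|\nabla k|^2\dd\theta=\int\big(\theta_e^2|\nabla h|^2+(n-1)k^2\big)\dd\theta .
\]
As $|w|^2=|\nabla h|^2+h^2$, formula \eqref{equation:Qsym} becomes
\[
\la Qe,e\ra=\frac n2\int\Big((m-|w|^2)\theta_e^2+|\nabla k|^2-2nk^2+h^2\Big)\dd\theta .
\]
The function $k$ is even, and the first nonzero eigenvalue of the sphere on even functions is $2n$. Hence $\int(|\nabla k|^2-2nk^2)\geq-2n(\int k)^2=-\frac2n\la P,e\ra^2$, which concludes the proof.
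\end{proof}

\subsection{The Steiner field of a median}

Let $T$ be any median on $Y$. For $y\in Y$ and a unit vector $\theta\in T_yY$, we set
\[
h(y,\theta):=T\big(\la\Psi_y,\theta\ra\big),\qquad P_T(y):=n\int h(y,\theta)\,\theta\dd\theta\in T_yY .
\]
We call $P_T$ the \emph{Steiner field} of $T$. If $T$ is evaluation at $z$, then $P_T(y)=\Psi_y(z)$, which vanishes only at $y=z$. In general $h$ is odd in $\theta$. By \eqref{equation:sup} and Lemma \ref{lemma:charts}, both $h$ and $P_T$ are bounded by $C$ and $C$-Lipschitz.

\begin{proposition}\label{proposition:derivative}
There is $C_1>0$, depending only on $g_0$, such that the compact convex sets
\[
\mc K_y:=\big\{\one+QA+E\ :\ Q=Q^*,\ 0\leq Q\leq C_1,\ |E|\leq C_1\eps\Tr Q\big\}\subset\mathrm{End}(T_yY)
\]
have the following properties for $\eps$ small.
\begin{enumerate}[label=(\roman*)]
\item For every median $T$ and almost every $y$, the endomorphism $-\nabla P_T(y)$ is within distance $C|P_T(y)|^2$ of $\mc K_y$.
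\item Every $J\in\mc K_y$ satisfies $\det J\geq1$, with equality only if $J=\one$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(y,\theta)$ be an interior point of the unit tangent bundle $SY$ at which $h$ is differentiable. Write $h=h(y,\theta)$ and $\ell=\la\Psi_y,\theta\ra$. The compact set $H:=\{W\in K_y:\la W,\theta\ra=h\}$ is nonempty by \eqref{equation:sup}. If $(y,\theta)$ moves for time $\tau$ with velocity $\xi=(e,\theta')$, split into horizontal and vertical parts, then $\ell$ becomes
\[
\ell_\tau=\ell+\tau\,\lambda_\xi\circ\Psi_y+o(\tau),\qquad\lambda_\xi(W):=\la W,\theta'\ra-\la Z_e(W),\theta\ra ,
\]
uniformly on $Y$.

\begin{claim}
There is a probability measure $\mu$ on $H$ with $dh(\xi)=\int\lambda_\xi\dd\mu$ for all $\xi$.
\end{claim}

\begin{proof}
By the Hahn--Banach theorem, it suffices to show that $dh(\xi)\leq\max_H\lambda_\xi$ for all $\xi$. Let $b>\max_H\lambda_\xi$. By compactness, there is $\delta>0$ such that $\lambda_\xi\circ\Psi_y\leq b-2\delta$ wherever $|\ell-h|\leq\delta$. For small $\tau>0$, we then have $\ell_\tau<h+b\tau$ both where $\ell\leq h-\delta$ and where $h-\delta\leq\ell\leq h+\delta\tau$. In other words,
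\[
\{\ell_\tau\geq h+b\tau\}\subset\{\ell>h+\delta\tau\}.
\]
As $T(\ell)=h$, axiom (M2) forces $T(\ell_\tau)\leq h+b\tau$. Thus $dh(\xi)\leq b$.
\end{proof}

For almost every $y$, the claim applies to almost every $\theta$, and $\mu$ can be chosen measurably in $\theta$. Put $w:=\int W\dd\mu$ and $m:=\int|W|^2\dd\mu$, so that $|w|^2\leq m\leq C$. The vertical part of the claim gives $w=\nabla_\theta h+h\theta$. Since $\la W,\theta\ra=h$ on $H$, the horizontal part and Lemma \ref{lemma:charts}(iii) give
\[
-\nabla_eh=\theta_e+\tfrac12m\,\theta_{Ae}-h\la w,Ae\ra+O(\eps m|e|).
\]
Integrating against $n\theta\dd\theta$, we find $-\nabla P_T=\one+QA+E$, where $Q$ is given by \eqref{equation:Q} and $|E|\leq C\eps\int m$. By Lemma \ref{lemma:sphere}, $Q$ is symmetric and $Q+|P_T|^2\geq0$. As $n\geq3$, the same lemma gives $|E|\leq C\eps\Tr Q$. Clearly $|Q|\leq C$. Replacing $Q$ by $Q+|P_T|^2$ proves (i).

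If $Q\geq0$, the eigenvalues of $QA$ are nonnegative, so $\det(\one+QA)\geq1+\Tr(QA)\geq1+c\Tr Q$. The determinant is Lipschitz on bounded sets, hence
\[
\det(\one+QA+E)\geq1+(c-C\eps)\Tr Q .
\]
This proves (ii).
\end{proof}

\subsection{A two-point inequality}

We want to show that $P_T$ has at most one zero. When $Y$ has a boundary, an index count does not suffice, and we use an integrated form of Lemma \ref{lemma:sphere}. Let $P_T^0$ be the Steiner field defined with $g_0$ and $\Psi^0$ in place of $g$ and $\Psi$. We lift it to the light cone by
\[
\st_T(y):=\psi(y)+P^0_T(y)+\tfrac12|P^0_T(y)|^2\eta(y).
\]

\begin{proposition}\label{proposition:twopoint}
For every median $T$ and all $y_0,y_1\in Y$,
\[
\la\st_T(y_0),\eta(y_1)\ra\,\la\st_T(y_1),\eta(y_0)\ra\leq1 .
\]
\end{proposition}

\begin{proof}
A unit spacelike vector $b\in\R^{n+1,1}$ defines the round ball $\{\la\cdot,b\ra>0\}$ in $\Sph^n$. The ball with center $p$ and radius $\rho\in(0,\pi)$ corresponds to $b=(p,\cos\rho)/\sin\rho$. In these coordinates, the de Sitter space of all such $b$ has metric $(dp^2-d\rho^2)/\sin^2\rho$, and $-b$ corresponds to $(-p,\pi-\rho)$. In the stereographic chart of a pair $(\psi,\eta)$, the half-space $\{\la W,\theta\ra>t\}$ corresponds to $b=\theta+t\eta$. We first prove the inequality for a smooth analogue of a median.

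\medskip
\textbf{Step 1: the smooth case.} Let $\mathsf R\colon\Sph^n\to(0,\pi)$ be smooth, with $|\nabla\mathsf R|<1$ and $\mathsf R(-p)=\pi-\mathsf R(p)$. Its graph $\mc H=\{\rho=\mathsf R(p)\}$ is a spacelike hypersurface with $\mc H=-\mc H$.

Let $\psi,\eta\in\mc L$ satisfy $\la\psi,\eta\ra=-1$, and let $\theta$ be a unit vector in $V=\{\psi,\eta\}^\perp$. Along the null line $\theta+t\eta$, the radius $\rho$ decreases from $\pi$ to $0$ and $|dp|=|d\rho|$. So this line meets $\mc H$ exactly once, transversally, at some $t=h(\theta)$. The function $h$ is smooth and odd. Put
\[
P:=n\int h\,\theta\dd\theta,\qquad\st(\eta):=\psi+P+\tfrac12|P|^2\eta .
\]
Changing $\psi$ translates the origin of the chart by some $v\in V$, and replaces $h$ by $h-\theta_v$ and $P$ by $P-v$. Hence $\st(\eta)$ does not depend on $\psi$. We obtain a smooth map $\st\colon\mc L\to\mc L$, homogeneous of degree $-1$, with $\la\st(\eta),\eta\ra=-1$.

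To differentiate $\st$, choose $\psi=\st(\eta)$, so that $P=0$. The normal to $\mc H$ at $b=\theta+h\eta$ is timelike, so it can be written $\nu=\psi+w+\frac12m\eta$ with $w\in V$ and $m>|w|^2$. The relations $\la\nu,b\ra=0$ and $\la\nu,db\ra=0$ give $w=\nabla h+h\theta$. For $e\in V$, keep $\psi$ fixed and set
\[
\eta_\tau=\eta+\tau e+\tfrac12\tau^2|e|^2\psi,\qquad\theta_\tau=\theta+\tau\theta_e\psi\in\{\psi,\eta_\tau\}^\perp .
\]
At $\tau=0$ we have $\dot b=\theta_e\psi+he+\dot h\eta$, and $\la\nu,\dot b\ra=0$ reads $\dot h=-\frac12m\theta_e+h\la w,e\ra$. Therefore
\begin{equation}\label{equation:ds}
d\st(e)=-Qe,\qquad e\in V,
\end{equation}
where $Q$ is symmetric and positive definite by Lemma \ref{lemma:sphere}.

Since $T_\eta\mc L=V\oplus\R\eta$, homogeneity and the symmetry of $Q$ show that the $1$-form $\la\st,d\eta\ra$ on $\mc L$ is closed. As $\mc L$ is simply connected, this form equals $-d\log F$ for some $F>0$ homogeneous of degree $1$. The level set $S=\{F=1\}$ is an $n$-sphere, with tangent spaces $\{\st(\eta),\eta\}^\perp$.

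Fix $\eta_0\in S$, and consider $G(\eta):=-\la\eta,\st(\eta_0)\ra\geq0$ on $S$. It vanishes at exactly one point. At any other critical point, the null vector $\st(\eta_0)$ lies in the span of $\eta$ and $\st(\eta)$ and is not proportional to $\eta$. Hence $\st(\eta_0)=G(\eta)\st(\eta)$. Differentiating $\la\st,\dot\eta\ra=0$ along a curve in $S$ and using \eqref{equation:ds}, we get at such a point
\[
\Hess G(e,e)=-G\,\la Qe,e\ra<0,\qquad e\neq0.
\]
Thus all critical points in the connected set $\{G>0\}$ are nondegenerate maxima. Their basins for the gradient flow form a partition of this set into open sets, so there is only one of them, namely $\eta_0$. Hence $G\leq G(\eta_0)=1$. Exchanging the roles of the two points and using homogeneity, we obtain
\begin{equation}\label{equation:twopoint}
\la\st(\eta_0),\eta_1\ra\,\la\st(\eta_1),\eta_0\ra\leq1,\qquad\eta_0,\eta_1\in\mc L .
\end{equation}

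\textbf{Step 2: approximation.} For $p\in\Sph^n$, let $\delta_p(z)$ be the spherical distance from $p$ to $[\psi(z)]$. It is a bounded Lipschitz function on $Y$ by \eqref{equation:conformal}. Set $\mathsf R(p):=T(\delta_p)\in[0,\pi]$. By (M1) and \eqref{equation:sup}, the function $\mathsf R-\frac\pi2$ is odd and $1$-Lipschitz. Multiplying it by a constant slightly less than $1$ and mollifying, we find functions $\mathsf R_k$ as in Step 1 which converge uniformly to $\mathsf R$.

Fix $y\in Y$. Write $\ell=\la\Psi^0_y,\theta\ra$ and $h(\theta)=T(\ell)$, and let $(p,\rho)$ be the coordinates of $\theta+t\eta(y)$. Suppose that $t<t_1<h(\theta)$. Since $\Psi_y^0(Y)$ is bounded, the image of $\{\ell\geq t_1\}$ in $\Sph^n$ is relatively compact in the open ball $B(p,\rho)$. So $\{\ell\geq t_1\}\subset\{-\delta_p>-\rho_1\}$ for some $\rho_1<\rho$, and (M2) gives $\mathsf R(p)<\rho$. By oddness, $t>h(\theta)$ implies $\mathsf R(p)>\rho$.

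Given $\delta>0$, these strict inequalities at $t=h(\theta)\pm\delta$ hold for $\mathsf R_k$ when $k$ is large, for all $\theta$ at once by compactness. Hence the functions $h_k$ attached to $\mathsf R_k$ and $(\psi(y),\eta(y))$ converge uniformly to $h$. It follows that $\st_k(\eta(y))\to\st_T(y)$, and we pass to the limit in \eqref{equation:twopoint}.
\end{proof}

\begin{proposition}\label{proposition:zero}
There is $\delta_0>0$ such that the following holds for $\eps$ small. Let $T$ be a median and suppose that $P_T(y)=0$. Then $y$ is the only zero of $P_T$, and
\begin{equation}\label{equation:nondegenerate}
|P_T(y')|\geq c\,d(y,y')\qquad\text{if }d(y,y')\leq\delta_0 .
\end{equation}
If $y\notin\partial Y$, this zero has index $(-1)^n$.
\end{proposition}

\begin{proof}
We work in the lifts of finitely many coordinate balls and half-balls of $M$. At distance at most $\delta$ from $y$ we have $|P_T|\leq C\delta$. So, by Proposition \ref{proposition:derivative}, the coordinate derivative of $-P_T$ lies almost everywhere in the closed $C\delta$-neighborhood of $\mc K_y$. For small $\delta$, this neighborhood is a convex set of matrices which contains $\one$ and whose elements have bounded inverses. Integrating along segments, we get $P_T(y')=-J(y'-y)$ with $J=J(y')$ in this set. This gives \eqref{equation:nondegenerate}. It also gives the index, through the linear homotopy from $J$ to $\one$.

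Now let $y_0,y_1$ be two zeros. By \eqref{equation:sup} and Lemma \ref{lemma:charts}(i), we have $|P_T^0-P_T|\leq C\eps$, so $|P^0_T(y_i)|\leq C\eps$. Decompose
\[
\eta(y_1)=r(y_0,y_1)\,\psi(y_0)+v+s(y_1,y_0)\,\eta(y_0),\qquad v\in T_{y_0}Y .
\]
This vector is null, so Lemma \ref{lemma:osculating} gives $|v|^2=2r(y_0,y_1)s(y_1,y_0)\leq Cs(y_1,y_0)^2$. Hence
\[
-\la\st_T(y_0),\eta(y_1)\ra\geq s(y_1,y_0)-\la P^0_T(y_0),v\ra\geq(1-C\eps)\,s(y_1,y_0).
\]
The same holds with $y_0$ and $y_1$ exchanged. Proposition \ref{proposition:twopoint} and \eqref{equation:s} now yield $d(y_0,y_1)^2\leq C\eps$. For $\eps$ small, \eqref{equation:nondegenerate} forces $y_0=y_1$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of the comparison principle}

We fix $\eps>0$ for which the results above hold, and let $\mc U_{g_0}$ be the set of smooth metrics with $\|g-g_0\|_{C^2}<\eps$. Propositions \ref{proposition:derivative} and \ref{proposition:zero} apply to all medians, so $\eps$ does not depend on $N$, $g'$ or $f$.

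\begin{proof}[Proof of Theorem \ref{theorem:volume}]
Let $(T_x)_{x\in X}$ be given by Proposition \ref{proposition:medians}, and write $P(x,y):=P_{T_x}(y)$. Since $\Psi_y$ is $1$-Lipschitz, the function $h=T_x(\la\Psi_y,\theta\ra)$ is $1$-Lipschitz in $x$. Thus $P$ is Lipschitz in $(x,y)$. Almost everywhere, its derivative in $x$ is $B=n\int\theta\otimes d_xh\dd\theta$. For every linear isometry $O\colon T_xX\to T_yY$,
\[
\Tr(O^{-1}B)=n\int d_xh(O^{-1}\theta)\dd\theta\leq n .
\]
So $B$ belongs to the compact convex set $\mc B_{x,y}$ of linear maps whose singular values have sum at most $n$. Every such map satisfies $|\det B|\leq1$, with equality only if it is an isometry.

Proposition \ref{proposition:medians}(ii) and Lemma \ref{lemma:charts}(ii) show that $|P(x,y)-\Psi_y(\tilde fx)|\to0$ as $d(\tilde fx,y)\to\infty$. On the other hand, $|\Psi_y(\tilde fx)|$ stays bounded below by Lemma \ref{lemma:osculating}. Hence there is $R_1$ such that
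\begin{equation}\label{equation:far}
|P(x,y)-\Psi_y(\tilde fx)|<|\Psi_y(\tilde fx)|\qquad\text{if }d(\tilde fx,y)\geq R_1 .
\end{equation}
Moreover, $P(x,y)=\Psi_y(\tilde fx)$ for $x\in\partial X$.

Let $U$ be the set of $x\in X$ for which $P(x,\cdot)$ has a zero. By Proposition \ref{proposition:zero} this zero is unique, and we call it $\phi(x)$. By \eqref{equation:far}, it lies within distance $R_1$ of $\tilde fx$. Hence $U$ is closed and $\phi\colon U\to Y$ is continuous. The map $\phi$ is equivariant and equals $\tilde f$ on $\partial X$. It is locally Lipschitz, because \eqref{equation:nondegenerate} gives, for nearby $x,x'\in U$,
\[
c\,d(\phi(x),\phi(x'))\leq|P(x,\phi(x'))|\leq n\,d(x,x').
\]
The set $U_1:=\phi^{-1}(Y\setminus\partial Y)$ is open in $X$, since a zero of nonzero index persists.

\begin{claim}\label{claim:onto}
The map $\phi\colon U_1\to Y\setminus\partial Y$ is onto.
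\end{claim}

\begin{proof}
Fix $y\notin\partial Y$. The map $\Psi_y\circ\tilde f\colon X\to T_yY$ has degree $\pm\deg f\neq0$ at the origin. The linear homotopy from this map to $P(\cdot,y)$ has no zero on $\partial X$. By \eqref{equation:far} and the properness of $\tilde f$, it has no zero outside a compact set either. So $P(\cdot,y)$ has a zero.
\end{proof}

\begin{claim}\label{claim:jacobian}
If $\phi$ is differentiable at $x\in U_1$, then $|\det d\phi_x|\leq1$, with equality only if $d\phi_x$ is an isometry.
\end{claim}

\begin{proof}
Let $y=\phi(x)$ and $L=d\phi_x$. In local coordinates, set
\[
P_t(v,w):=t^{-1}P(x+tv,\ y+tLv+tw),\qquad v\in[-1,1]^n,\ |w|\leq\delta .
\]
As $t\to0$, we have $|P_t|\leq O(\delta)+o(1)$ on this set. Therefore the average of $\partial_vP_t$ over the set is $O(\delta)+o(1)$. By Proposition \ref{proposition:derivative}, the derivative $\partial_vP_t$ lies almost everywhere within $o(1)$ of the compact convex set
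\[
\{B-JL\ :\ B\in\mc B_{x,y},\ J\in\mc K_y\},
\]
and so does its average. Letting $t\to0$ and then $\delta\to0$, we find $B\in\mc B_{x,y}$ and $J\in\mc K_y$ with $JL=B$. Thus $|\det L|=|\det B|/\det J\leq1$. In case of equality, $J=\one$ and $B$ is an isometry.
\end{proof}

We now pass to the quotient by $\Gamma$, keeping the same notation. In case (a), the set $U=U_1$ is open, closed and nonempty. So $\phi\colon N\to M$ is a Lipschitz map, and it is homotopic to $f$ along geodesics. Hence
\begin{equation}\label{equation:degree}
|\deg f|\,\vol_g(M)=\Big|\int_N\det d\phi\,\dd\!\vol_{g'}\Big|\leq\vol_{g'}(N).
\end{equation}
In case (b), the two claims and the area formula give $\vol_g(M)\leq\vol_{g'}(U_1)\leq\vol_{g'}(N)$. This proves the inequality.

Suppose that equality holds. In case (b), the closed set $U$ then has full measure, so $U=N$. Thus in both cases $\phi\colon N\to M$ is Lipschitz and homotopic to $f$ relative to the boundary, and \eqref{equation:degree} holds with equality. By Claim \ref{claim:jacobian}, after reversing the orientation of $N$ if necessary, $d\phi$ is almost everywhere an orientation-preserving isometry. By Reshetnyak's theorem for Riemannian manifolds \cite{KMS19}, a Lipschitz map with this property is a smooth local isometry in the interior of $N$.

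In case (a), $\phi$ is therefore a Riemannian covering. In case (b), it maps the interior to the interior, being open there, and the boundary to the boundary. It is thus a proper local isometry of degree one between the interiors, hence a distance-preserving homeomorphism $N\to M$. It is a smooth diffeomorphism up to the boundary, because it equals $f$ on $\partial N$ and intertwines the normal exponential maps. The converse implication is clear.
\end{proof}

\subsection{Equality of volumes}

To deduce rigidity, we need to know that the marked data determine the volume. With boundary, this follows from Santal\'o's formula. For closed negatively curved manifolds, Hamenst\"adt \cite{Ham99} proved it when one of the Anosov splittings is $C^1$. We cannot assume this regularity, so we give an argument which avoids it. It combines the symplectic interpretation of the temporal distance \cite{KB94} with Minty's parametrization of monotone sets \cite{Min62}.

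\begin{lemma}\label{lemma:volumes}
If $g$ and $g'$ are Anosov metrics on a closed manifold $M$ and $L_{g'}=L_g$, then $\vol_{g'}(M)=\vol_g(M)$.
\end{lemma}

\begin{proof}
The two geodesic flows are H\"older orbit equivalent \cite[Appendix B]{GKL22}. By Liv\v sic's theorem, there is then a homeomorphism $\kappa$ conjugating the flow of $g'$ to that of $g$. For either flow, let $\alpha$ be the contact form. In a flow box, the Liouville measure is the product of $dt$ and a fixed multiple of the measure $|(d\alpha)^{n-1}|$ on a transversal. The map $\kappa$ induces homeomorphisms between small transversals, which we also denote by $\kappa$. By symmetry, it suffices to show that these do not decrease the measure of Borel sets.

Near a point of a transversal, choose coordinates $(a,b)\in\R^{n-1}\times\R^{n-1}$ such that, at this point, $d\alpha=\sum da_i\wedge db_i$ and the unstable and stable spaces are $\{b=0\}$ and $\{a=0\}$. Two nearby points $p,p'$ are opposite vertices of a quadrilateral whose sides lie alternately in weak unstable and weak stable leaves. Lift the sides successively to strong leaves. The resulting path closes up after flowing for some time $\Delta(p,p')$, and $\kappa$ preserves $\Delta$. The form $\alpha$ vanishes on strong leaves. So, by Stokes' formula and with a suitable sign convention, $\Delta$ is the symplectic area of the quadrilateral. As the Anosov splitting is continuous, for each $\delta>0$ we have, in a small enough neighborhood,
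\begin{equation}\label{equation:temporal}
|\Delta(p,p')-a\cdot b|\leq\delta\,(|a|^2+|b|^2),\qquad(a,b)=p'-p .
\end{equation}

Use such coordinates at a point and at its image, with a small fixed $\delta$. Write $\kappa=(\kappa_1,\kappa_2)$ and $\kappa_\pm=\kappa_1\pm\kappa_2$. The form $a\cdot b=\frac14(|a+b|^2-|a-b|^2)$ is positive definite on each of the complementary subspaces $V_j=\{b=ja\}$, $j=1,2$. Applying \eqref{equation:temporal} to both flows, we get
\[
|p'-p|+|\kappa_-(p')-\kappa_-(p)|\leq C\,|\kappa_+(p')-\kappa_+(p)|\qquad\text{if }p'-p\in V_j .
\]
On each slice parallel to $V_j$, the map $\kappa_+$ is therefore injective. It is open by invariance of domain, and both its inverse $G$ and $\kappa_-\circ G$ are Lipschitz. Consider the set where one of these two maps is not differentiable, or where $dG$ is singular. Its image under $G$ is null, by Rademacher's theorem and the area formula. Off this image, $\kappa$ is differentiable along the slice.

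Thus $\kappa$ has all partial derivatives almost everywhere, in coordinates adapted to $V_1\oplus V_2$. It is then approximately differentiable almost everywhere \cite[3.1.4]{Fed69}. At such a point, apply \eqref{equation:temporal} with $\delta\to0$, in coordinates adapted to this point and to its image. It shows that the approximate differential preserves the nondegenerate quadratic form $a\cdot b$, so its determinant is $\pm1$. Up to a null set, the domain is a countable union of sets on which $\kappa$ is Lipschitz \cite[3.1.8]{Fed69}. As $\kappa$ is injective, the area formula shows that it does not decrease measure.
\end{proof}

\subsection{Proof of the rigidity theorems}

\begin{proof}[Proof of Theorems \ref{theorem:boundary} and \ref{theorem:closed}]
Let $\mc U$ be the union of the sets $\mc U_{g_0}$ over all metrics $g_0$ of Epstein type, and let $g\in\mc U$. Then $g$ is negatively curved with strictly convex boundary. It is therefore of Anosov type, or Anosov if $M$ is closed. Under the hypothesis of either theorem, the identity map $(M,g')\to M$ dominates $g$.

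The two volumes are equal. In the closed case this is Lemma \ref{lemma:volumes}. With boundary, $g$ and $g'$ have the same lens data, after pulling back one of them by a diffeomorphism fixing $\partial M$ \cite[Lemmas 2.2 and 2.3]{EL23}. For both metrics, the geodesics trapped in the past or in the future have zero Liouville measure \cite[Section 2.4]{Gui17}. Santal\'o's formula then expresses the volume in terms of the lens data.

We are thus in the equality case of Theorem \ref{theorem:volume}. The identity is homotopic, relative to the boundary, to a Riemannian covering $\phi\colon(M,g')\to(M,g)$. This covering has degree one, so it is an isometry.
\end{proof}

\end{document}
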